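\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{\LARGE\bf Optimal error bounds for Bellman equations via bounded variation controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An optimal control of a diffusion may have infinite variation on every time interval, whereas a numerical method changes its control finitely many times. Two known error bounds for degenerate Hamilton--Jacobi--Bellman equations with Lipschitz data reflect this difficulty. For general monotone finite difference schemes, the bounds of Barles and Jakobsen have order $1/2$ on one side and only $1/5$ on the other. For piecewise constant policies, the known order is $1/4$ in the time step.

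We prove that the optimal order is $1/2$ in both problems. More generally, the error of any stable monotone scheme is bounded, on both sides, by a constant times the sum of $\eps$ and its consistency error at scale $\eps$. The scheme need not be convex, and no regularity of its coefficients is required. The proofs replace a chattering control by a control of bounded variation, and keep the two trajectories close by means of a Gaussian coupling.
\end{abstract}

\section{Introduction}
Monotone, stable and consistent approximations of Hamilton--Jacobi--Bellman equations converge, by the theorem of Barles and Souganidis~\cite{BS}. Their speed of convergence is harder to determine, and a simple example shows one of the reasons. Let $X$ be a real Brownian motion starting at $0$, and consider the problem of minimizing
\begin{equation}\label{intro}
\E\int_0^T|\alpha_t-\sin X_t|\,dt
\end{equation}
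among adapted controls $\alpha$ with values in $[-1,1]$. The optimal control is $\alpha_t=\sin X_t$, and its total variation is infinite on every interval. Thus chattering, which in Fuller's deterministic example takes place near a single instant, takes place here at all times. If the control also acts on a degenerate diffusion coefficient, then neither the optimal control nor the second derivatives of the value function have any a priori modulus of continuity.

On the side of control theory, the question is how much is lost by keeping the control constant on intervals of length $\tau$. For Lipschitz data, Krylov~\cite{K99} bounded the loss by $C\tau^{1/6}$. Jakobsen, Picarelli and Reisinger~\cite{JPR} improved this to $C\tau^{1/4}$, which is the limit of their argument by mollification and Taylor expansion. In the problem~\eqref{intro} the loss is of order $\tau^{1/2}$.

On the side of numerical analysis, first order equations were treated by Crandall and Lions~\cite{CL}, and the first rates for degenerate second order Bellman equations are due to Krylov~\cite{K97,K00}. His method of shaking the coefficients produces a smooth subsolution within $O(\eps)$ of the solution $u$, and this bounds the numerical solution $v$ from below. Smooth supersolutions close to $u$ do not exist in general. Barles and Jakobsen~\cite{BJ05,BJ07} replaced them by solutions of a system with switching costs, and obtained
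\begin{equation}\label{bj}
-C\big(\eps+\cE(\eps)\big)\leq v-u\leq C\big(\eps^{1/3}+\cE(\eps)\big),
\end{equation}
where $\cE(\eps)$ is the consistency error on functions that are smooth at scale $\eps$. For the finite difference schemes of~\cite{KD,BZ}, this gives the orders $1/2$ and $1/5$. Symmetric bounds are known when the numerical solution is itself Lipschitz and depends in a Lipschitz way on the coefficients~\cite{BJ02}. This covers semi-Lagrangian schemes~\cite{DJ} and, by a theorem of Krylov~\cite{K05}, finite differences along fixed directions whose weights have Lipschitz square roots. To our knowledge, it has remained open whether the loss in~\eqref{bj} can be removed for general monotone schemes.

\medskip

We answer both questions. Theorem~\ref{thm:pc} gives the order $1/2$ for piecewise constant policies. Theorem~\ref{thm:scheme} replaces $\eps^{1/3}$ by $\eps$ in~\eqref{bj}, and hence gives the order $1/2$ for general monotone finite differences (Corollary~\ref{cor:fd}). Both orders are optimal.

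Our construction resembles the treatment of deterministic chattering by Caponigro, Ghezzi, Piccoli and Tr\'elat~\cite{CGPT}. They discard the optimal control on a short window, replace it by a control of uniformly bounded variation that reaches the same point, and pay a power of the length of the window. We make such a replacement on every window of length about $\eps^2$. The point to be reached is now the vector formed by the integrated drift, covariance and cost. The replacement is known only at the end of the window, so it cannot be applied along the original noise. The part played in~\cite{CGPT} by local controllability is taken by a coupling, under which the replacement is applied along a second Brownian motion while the gap between the two trajectories remains Gaussian and of size $\eps$. In particular, the errors of successive windows do not add up. Moreover, expectations along the new trajectory depend smoothly on its starting point, and they supply the missing test functions.

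Several tools come from elsewhere. The coupling is an intertwining in the spirit of~\cite{RP,DF}, and may be viewed as a Kalman filter with a prescribed error covariance. The passage from averaged to ordinary controls is related to sum-up rounding~\cite{SBD} and to the linear dependence argument of~\cite{BG}. Our smooth subsolution is a variant of Krylov's, and the lower bound for $v-u$ is the known one. Using only test functions of a prescribed scale is also the principle of~\cite{CS}, which concerns uniformly elliptic equations.

Section~\ref{sec:main} contains the statements and Section~\ref{sec:proofs} the proofs. The optimality of the exponents is checked in Appendix~\ref{app:sharp}, and an auxiliary smoothing result is proved in Appendix~\ref{app:smooth}.

\section{Main results}\label{sec:main}
\subsection{Regularization of stochastic controls}
Let $T>0$ and let $A$ be a compact metric space. Let $\sigma,b,f,c$ be continuous functions on $[0,T]\times\R^d\times A$, with values in $\R^{d\times d'}$, $\R^d$, $\R$ and $\R$ respectively, and let $g:\R^d\to\R$. We write $q=(\sigma,b,f)$ and use Euclidean norms. Our standing assumption is that, for some $L\geq1$, each function $\chi$ among $q(\cdot,\cdot,a)$, $c(\cdot,\cdot,a)$ and $g$ satisfies
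\begin{equation}\label{H}\tag{H}
|\chi|\leq L,\qquad |\chi(t,x)-\chi(s,y)|\leq L\big(|x-y|+|t-s|^{1/2}\big).
\end{equation}
No ellipticity is assumed. The coefficient $c$ will be used from Section~\ref{sec:schemes} on.

A \emph{control} is a progressively measurable process $\alpha$ with values in $A$. Consider the system
\begin{equation}\label{sde}
dX_s=b(s,X_s,\alpha_s)\,ds+\sigma(s,X_s,\alpha_s)\,dW_s,\qquad X_t=x,
\end{equation}
driven by a Brownian motion $W$, and the value function
\begin{equation}\label{value}
u(t,x)=\inf_\alpha\E\Big[\int_t^Tf(s,X_s,\alpha_s)\,ds+g(X_T)\Big].
\end{equation}
If $T$ and $t$ are multiples of $\tau>0$, we denote by $u^\tau(t,x)$ the same infimum over the controls that are constant on each interval $[k\tau,(k+1)\tau)$.

\begin{theorem}\label{thm:pc}
Assume~\eqref{H}. There exists $C$, depending only on $L,T,d$, such that
$$
0\leq u^\tau-u\leq C\tau^{1/2}.
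$$
\end{theorem}

\begin{remark}
Add to the cost $\lambda$ times the number of switchings, which is the total variation of the control for the discrete metric on $A$. For $\lambda\leq1$, taking $\tau$ of order $\lambda^{2/3}$ shows that the value at time $0$ increases by at most $C\lambda^{1/3}$. This is a stochastic counterpart of the rate in~\cite{CGPT}. For finite $A$, the exponent $1/3$ already appears in~\cite{BJ05,BJ07}, and it is the origin of the term $\eps^{1/3}$ in~\eqref{bj}.
\end{remark}

\subsection{Rate of convergence of monotone schemes}\label{sec:schemes}
For a constant triple $q=(\sigma,b,f)$, set
$$
\cL^q\varphi=\partial_t\varphi+\tfrac12\tr(\sigma\sigma^\top D^2\varphi)+b\cdot D\varphi,
$$
where $D$ denotes differentiation in space. At a point $z=(t,x)$, let
$$
F[\varphi](z)=\sup_{a\in A}\big\{-\cL^{q(z,a)}\varphi(z)-c(z,a)\varphi(z)-f(z,a)\big\}.
$$
We consider the equation
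\begin{equation}\label{hjb}\tag{HJB}
F[u]=0\quad\text{in }[0,T)\times\R^d,\qquad u(T,\cdot)=g.
\end{equation}
We use the following classical facts (see~\cite{FS,YZ}). Under~\eqref{H}, the equation has a unique bounded continuous viscosity solution $u$. It is Lipschitz in $x$ and $1/2$-H\"older in $t$, with constants depending only on $L,T,d$. If $c=0$, it is given by~\eqref{value} and satisfies the dynamic programming principle: \eqref{value} remains true with $(T,g)$ replaced by $(t',u(t',\cdot))$, for $t\leq t'\leq T$.

Let $\Gamma$ be a closed subset of $[0,T]\times\R^d$, for instance a grid. Set $\Gamma_T=\Gamma\cap\{t=T\}$ and $\Gamma'=\Gamma\setminus\Gamma_T$.

\begin{definition}
A \emph{scheme} assigns a real number $S(z,v)$ to each $z\in\Gamma'$ and each bounded continuous function $v$ on $\Gamma$. It is \emph{monotone} if $S(z,v)\geq S(z,\varphi)$ whenever $v\leq\varphi$ on $\Gamma$ and $v(z)=\varphi(z)$.
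\end{definition}

\begin{definition}\label{def:cons}
Fix an integer $r\geq2$. The \emph{consistency error} $\cE(K,\eps)$ is the supremum of $|S(z,\varphi)-F[\varphi](z)|$ over all $z\in\Gamma'$ and all smooth $\varphi$ on $[0,T]\times\R^d$ such that
$$
|\varphi|\leq K,\qquad|\partial_t^iD^j\varphi|\leq K\eps^{1-2i-j}\quad\text{for }1\leq i+j\leq r.
$$
\end{definition}

This way of measuring consistency follows~\cite{BJ07}.

\begin{theorem}\label{thm:scheme}
Assume~\eqref{H}, and let $u$ be the solution of~\eqref{hjb}. Let $S$ be a monotone scheme, and let $v$ be a continuous function on $\Gamma$ such that $|v|\leq L'$ and $S(\cdot,v)=0$ on $\Gamma'$. There exist $K$ and $C$, depending only on $L,L',T,d,r$, such that, for every $\eps\in(0,1]$,
$$
\sup_\Gamma|v-u|\leq C\Big(\sup_{\Gamma_T}|v-g|+\eps+\cE(K,\eps)\Big).
$$
\end{theorem}

\begin{remark}
Continuity of $v$ is automatic on a discrete grid, and no modulus of continuity of $v$ enters the estimate. The map $S$ need not be convex in $v$ or continuous in $z$. Stationary equations are covered by Remark~\ref{rk:stat}.
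\end{remark}

Let us apply the theorem to finite differences. Let $h\in(0,1]$, $\tau\leq1/(2L)$ and $\Gamma=\{0,\tau,\dots,T\}\times h\mathbb Z^d$. For $z=(t,x)\in\Gamma'$, consider operators
$$
\Delta_z^a\phi=\sum_{y\in h\mathbb Z^d}p(z,a,y)\big(\phi(x+y)-\phi(x)\big),
$$
where $p\geq0$ and $\sum_yp(z,a,y)$ is bounded in $(z,a)$. Assume that, for smooth $\phi$,
\begin{multline}\label{fdcons}
\big|\Delta_z^a\phi-\tfrac12\tr\big(\sigma\sigma^\top(z,a)D^2\phi(x)\big)-b(z,a)\cdot D\phi(x)\big|\\
\leq L\big(h\|D^2\phi\|_\infty+h^2\|D^3\phi\|_\infty+h^2\|D^4\phi\|_\infty\big).
\end{multline}
The weights may depend on $(z,a)$ in an arbitrary way. The implicit scheme is
$$
\sup_{a\in A}\Big\{\frac{v(t,x)-v(t+\tau,x)}\tau-\Delta_z^av(t,\cdot)-c(z,a)v(z)-f(z,a)\Big\}=0.
$$
In the explicit scheme, $\Delta_z^a$ acts on $v(t+\tau,\cdot)$, and one requires $\tau\sum_yp\leq1$.

\begin{corollary}\label{cor:fd}
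Assume~\eqref{H} and~\eqref{fdcons}. Every bounded solution $v$ of either scheme with $v(T,\cdot)=g$ satisfies
$$
\sup_\Gamma|v-u|\leq C\big(\tau^{1/4}+h^{1/2}\big),
$$
where $C$ depends only on $L,T,d$.
\end{corollary}

Indeed, both schemes are monotone, and the discrete maximum principle gives $(1-\tau L)\|v(t,\cdot)\|_\infty\leq\|v(t+\tau,\cdot)\|_\infty+\tau L$, which bounds $v$. With $r=4$, Taylor's formula gives $\cE(K,\eps)\leq CK(\tau\eps^{-3}+h\eps^{-1}+h^2\eps^{-3})$, and we take $\eps=\max(\tau^{1/4},h^{1/2})$. For comparison, the upper bound for $v-u$ given by~\eqref{bj} is $C(\tau^{1/10}+h^{1/5})$.

\section{Proofs}\label{sec:proofs}
The letter $C$ denotes constants that depend only on the quantities listed in the theorem being proved. We write $C(j)$ if they also depend on an order of differentiation. The centered Gaussian density with covariance $\Sigma$ is denoted by $\gamma_\Sigma$.

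\subsection{Proof of Theorem~\ref{thm:pc}}
The proof has three steps. We first freeze time and state, but not the control, in the coefficients. We then show that the covariance used by a control during one window can be reproduced along another Brownian motion (Lemma~\ref{lem:coupling}). Finally, we choose a single element of $A$ per window, so that the integrated coefficients are reproduced up to a remainder of order $\tau$ (Lemma~\ref{lem:round}).

Let $t_k=t_0+k\tau$ for $0\leq k\leq N$, let $I_k=[t_k,t_{k+1}]$, and let $x_0\in\R^d$. Let $\alpha$ be a control on the canonical space of a Brownian motion $B$ indexed by $[t_0,t_N]$. We denote by $\cF_k$ the $\sigma$-field generated by $B$ up to time $t_k$, and by $\E_k$ integration with this part of the path held fixed. Set $Y_0=x_0$ and $Y_{k+1}=Y_k+\beta_k+M_k$, where
$$
M_k=\int_{I_k}\sigma(t_k,Y_k,\alpha_s)\,dB_s,\qquad
(Q_k,\beta_k,f_k)=\int_{I_k}(\sigma\sigma^\top,b,f)(t_k,Y_k,\alpha_s)\,ds.
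$$
Let $X^\alpha$ be the solution of~\eqref{sde} driven by $B$ and starting from $(t_0,x_0)$. By~\eqref{H} and Gronwall's lemma,
\begin{equation}\label{euler}
\max_k\E|Y_k-X^\alpha_{t_k}|^2\leq C\tau,\qquad
\E\Big|\sum_kf_k-\int_{t_0}^{t_N}f(s,X_s^\alpha,\alpha_s)\,ds\Big|\leq C\tau^{1/2}.
\end{equation}

\begin{lemma}\label{lem:coupling}
Let $\Sigma_0$ be a deterministic symmetric matrix, let $\sigma_k$ be bounded $\cF_{k+1}$-measurable matrices of a common size, and set $\Sigma_{k+1}=\Sigma_k-Q_k+\tau\sigma_k\sigma_k^\top$. Assume that $\Sigma_k-Q_k\geq\frac12\eps^2I$ for some $\eps>0$ and all $k<N$. Let $Z_0$ have density $\gamma_{\Sigma_0}$ and let $W$ be a Brownian motion, with $B,Z_0,W$ independent under $\PP$. Define
$$
Z_{k+1}=Z_k-M_k+\sigma_k(W_{t_{k+1}}-W_{t_k}),\qquad
\ell_k(y)=\frac{\gamma_{\Sigma_k-Q_k}(y-M_k)}{\gamma_{\Sigma_k}(y)}.
$$
Then:
\begin{itemize}
\item[$(i)$] almost surely, $\E_k\ell_k(y)=1$ for every $y\in\R^d$;
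\item[$(ii)$] $\hat\PP=\prod_{k<N}\ell_k(Z_k)\,\PP$ is a probability under which $B$ keeps its law, and $\hat\E|Z_k|^2=\E\tr\Sigma_k$;
\item[$(iii)$] under $\hat\PP$, $W$ is a Brownian motion for a filtration $(\cG_t)$ such that $Z_0$ is $\cG_{t_0}$-measurable and $\cF_{k+1}\subset\cG_{t_k}$ for every $k<N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M_k(t)$ and $Q_k(t)$ be the integrals defining $M_k$ and $Q_k$, stopped at $t\in I_k$. The derivative of $\gamma_\Sigma$ with respect to $\Sigma$, in a direction $Q$, is $\frac12\tr(QD^2\gamma_\Sigma)$. By It\^o's formula, the bounded process $\gamma_{\Sigma_k-Q_k(t)}(y-M_k(t))$ is therefore a martingale. This gives $(i)$ for each $y$, and then for all $y$ at once by continuity.

Let $\mathcal H_k$ be generated by $Z_0$ and by $B$ and $W$ up to time $t_k$. By $(i)$, $\Pi_k=\prod_{j<k}\ell_j(Z_j)$ is an $(\mathcal H_k)$-martingale. Hence $\hat\PP$ is a probability, with density $\Pi_k$ on $\mathcal H_k$. Now fix the whole path of $B$, and suppose that $Z_k$ has density $\gamma_{\Sigma_k}$ under $\Pi_k\PP(\cdot\mid B)$, as is the case for $k=0$. After multiplication by $\ell_k(Z_k)$, the vector $Z_k-M_k$ has density $\gamma_{\Sigma_k-Q_k}$. Adding the independent Gaussian vector $\sigma_k(W_{t_{k+1}}-W_{t_k})$ gives the density $\gamma_{\Sigma_{k+1}}$. By induction, $\E[\Pi_k\mid B]=1$ and $\E[\Pi_k|Z_k|^2\mid B]=\tr\Sigma_k$, which proves $(ii)$.

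For $t_k\leq t<t_{k+1}$, let $\cG_t$ be generated by $Z_0$, $\cF_{k+1}$ and $W$ up to time $t$, and let $\cG_{t_N}=\mathcal H_N$. The density $\Pi_{k+1}$ of $\hat\PP$ on $\mathcal H_{k+1}$ is $\cG_{t_k}$-measurable. So the increments of $W$ on $I_k$ remain Brownian and independent of $\cG_{t_k}$ under $\hat\PP$, and $(iii)$ follows.
\end{proof}

\begin{lemma}\label{lem:round}
Let $n=d^2+d+2$. There exist $\cF_k$-measurable positive measures $\nu_k$ of mass $n$ on $[0,T]\times\R^d\times A$, with $\nu_0$ deterministic, and $\cF_{k+1}$-measurable points $e_k=(s_k,y_k,a_k)$ with $s_k\leq t_k$, such that
\begin{gather}
\tau(\sigma\sigma^\top,b,f)(e_k)=(Q_k,\beta_k,f_k)+\tau\int(\sigma\sigma^\top,b,f)\,d(\nu_k-\nu_{k+1}),\label{balance}\\
\sum_{k<N}\E\big(|y_k-Y_{k+1}|^2+t_{k+1}-s_k\big)\leq C.\label{age}
\end{gather}
\end{lemma}

\begin{proof}
Set $p_k(s,y,a)=|y-Y_k|^2+t_k-s$, and $\nu_0=n\delta_{(t_0,x_0,a)}$ for some $a\in A$. Suppose that $\nu_k$ is constructed and is carried by the compact set $\{(t_j,Y_j):j\leq k\}\times A$. The measure
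$$
\nu_k+\frac1\tau\int_{I_k}\delta_{(t_k,Y_k,\alpha_s)}\,ds
$$
has mass $n+1$. By Carath\'eodory's theorem, there is a positive measure on the same set, with at most $n+1$ atoms, which has the same mass and gives the same integral to $(\sigma\sigma^\top,b,f,p_{k+1})$. By Filippov's selection lemma it can be chosen $\cF_{k+1}$-measurably. One of its atoms has weight at least $1$. We call the first such atom $e_k$, and subtract $\delta_{e_k}$ to obtain $\nu_{k+1}$. This gives~\eqref{balance}, and also
$$
p_{k+1}(e_k)+\int p_{k+1}\,d\nu_{k+1}=\int p_{k+1}\,d\nu_k+|Y_{k+1}-Y_k|^2+\tau.
$$
Since $\E_k|y-Y_{k+1}|^2\leq(1+\tau)|y-Y_k|^2+C\tau$, the nonnegative numbers $P_k=\E\int p_k\,d\nu_k$ satisfy $P_0=0$ and
$$
\E\,p_{k+1}(e_k)+P_{k+1}\leq(1+\tau)P_k+C\tau.
$$
Hence $P_k\leq C$, and summation over $k$ gives~\eqref{age}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
Only the upper bound needs a proof. Take $t_N=T$ and an arbitrary control $\alpha$. We apply Lemma~\ref{lem:coupling} with
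$$
\eps^2=2(n+1)L^2\tau,\qquad\sigma_k=\sigma(e_k),\qquad\Sigma_k=\eps^2I-\tau\int\sigma\sigma^\top d\nu_k.
$$
The recursion for $\Sigma_k$ follows from~\eqref{balance}, and $\Sigma_k-Q_k\geq\frac12\eps^2I$ because $\sigma\sigma^\top\leq L^2I$.

We work under $\hat\PP$. The control equal to $a_k$ on $[t_k,t_{k+1})$ is adapted to $(\cG_t)$. Let $X$ be the corresponding solution of~\eqref{sde}, driven by $W$ and starting from $(t_0,x_0)$. Let $\tilde X$ start from the same point and satisfy $d\tilde X=b(e_k)\,ds+\sigma(e_k)\,dW$ on $I_k$. By~\eqref{balance},
$$
\tilde X_{t_k}-Y_k=Z_k-Z_0+\tau\int b\,d(\nu_0-\nu_k).
$$
It follows that $\hat\E|\tilde X_s-Y_{k+1}|^2\leq C\tau$ for $s\in I_k$. By~\eqref{H}, for such $s$,
\begin{equation}\label{coef}
\hat\E|q(s,X_s,a_k)-q(e_k)|^2\leq C\big(\hat\E|X_s-\tilde X_s|^2+\tau+\E\,p_{k+1}(e_k)\big).
\end{equation}
By~\eqref{age}, the time integral of the last term is at most $C\tau$. Gronwall's lemma then gives $\hat\E|X_s-\tilde X_s|^2\leq C\tau$ on $[t_0,T]$. Moreover, $|\tau\sum_kf(e_k)-\sum_kf_k|\leq C\tau$ by~\eqref{balance}. Using~\eqref{coef} once more, we obtain
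$$
\hat\E\Big[\sum_k\int_{I_k}f(s,X_s,a_k)\,ds+g(X_T)\Big]\leq\E\Big[\sum_kf_k+g(Y_N)\Big]+C\tau^{1/2}.
$$

The left-hand side is at least $u^\tau(t_0,x_0)$, although the filtration is larger than that of $W$. Indeed, by discrete dynamic programming, $u^\tau(t_k,x)$ is the minimum, over constant controls on $I_k$, of the expectation of the running cost plus $u^\tau(t_{k+1},X_{t_{k+1}})$. Thus $u^\tau(t_k,X_{t_k})$ plus the accumulated cost is a $(\cG_{t_k})$-submartingale. By~\eqref{euler}, the right-hand side is at most the cost of $\alpha$ plus $C\tau^{1/2}$. We conclude by minimizing over $\alpha$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scheme}}
We start from a smooth approximate subsolution $\psi$ close to $u$. It may be far from a supersolution, but its defect, integrated along a nearly optimal trajectory, is of order $\eps$. We regularize the control of this trajectory by Lemma~\ref{lem:coupling}, and kill the new trajectory at a rate that dominates a multiple of the defect. The probability of survival is smooth at scale $\eps$ (Lemma~\ref{lem:reg}) and close to one (Lemma~\ref{lem:large}). Subtracting a small multiple of it from $\psi$ cancels the defect at the point where the scheme is tested (Proposition~\ref{prop:touch}).

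Extend the data by constants in time outside $[0,T]$, solve~\eqref{hjb} on $[-7,T]$, and set $u(t,\cdot)=g$ for $t>T$. The function $f+cu$ satisfies~\eqref{H} after an increase of $L$. In this section and in Appendix~\ref{app:smooth} we write $f$ for $f+cu$. By uniqueness, $u$ is then the value function~\eqref{value} for $t\leq T$, and
\begin{equation}\label{Fnew}
F[\varphi]=\sup_{a\in A}\big\{-\cL^{q(\cdot,a)}\varphi-f(\cdot,a)-c(\cdot,a)(\varphi-u)\big\}.
\end{equation}
Fix $\eps\in(0,1]$, and set $T_\eps=T+2\eps^2$ and $\rho_y(\xi)=1+|\xi-y|^2/\eps^2$. The following lemma is proved in Appendix~\ref{app:smooth}.

\begin{lemma}\label{lem:smooth}
There exist smooth functions $\psi,\tilde\psi$ on $[0,T_\eps]\times\R^d$, and constants $L_1,L_2>0$ depending only on $L,T,d$, with the following properties.
\begin{itemize}
\item[$(i)$] $|\psi-u|\leq C\eps$, and $|\partial_t^iD^j\psi|\leq C(i+j)\,\eps^{1-2i-j}$ for $i+j\geq1$. The same holds for $\tilde\psi$.
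\item[$(ii)$] For $e=(t',y,a)$ and $0\leq t'\leq s\leq t'+\eps^2$, the function
$$
R^e(s,\xi)=\cL^{q(e)}\tilde\psi(s,\xi)+f(e)+L_1\eps\rho_y(\xi)
$$
is nonnegative, and $|D^jR^e|\leq C(j)\,\eps^{-j}R^e$.
\item[$(iii)$] If moreover $z=(t,x)$ satisfies $|t-s|\leq\eps^2$ and $|x-\xi|\leq\eps$, then
$$
-C\eps\leq\cL^{q(z,a)}\psi(z)+f(z,a)\leq L_2R^e(s,\xi).
$$
\end{itemize}
\end{lemma}

Let $z_0=(t_0,x_0)\in[0,T]\times\R^d$. The construction involves three constants $L_3>0$, $\kappa\geq4$ and $T_0\in(0,1]$, to be chosen later. Until then, the constants $C$ and $C(j)$ do not depend on them. Set $t_N=\min(t_0+T_0,T_\eps)$, and divide $[t_0,t_N]$ into windows $I_k$ of equal length $\tau\leq\eps^2/(2L^2)$. By dynamic programming and~\eqref{euler}, there is a control $\alpha$ such that
\begin{equation}\label{nearopt}
\E\Big[\sum_kf_k+u(t_N,Y_N)\Big]\leq u(z_0)+C\eps.
\end{equation}
If $t_N>T$, any control can be used on $[T,t_N]$, at a price $O(\eps)$.

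We denote by $\langle\cdot\rangle_k$ the average of a function of $a$ over the values $a=\alpha_s$, $s\in I_k$. The regularized control is the relaxed control given on $I_k$ by this average, so it switches only at the times $t_k$. Its trajectories satisfy
\begin{equation}\label{replay}
dX_s=\tau^{-1}\beta_k\,ds+\sigma_k\,dW_s\quad\text{on }I_k,\qquad\sigma_k=(Q_k/\tau)^{1/2},
\end{equation}
and their generator on $I_k$ is the constant coefficient operator $\cL_k=\langle\cL^{q(t_k,Y_k,a)}\rangle_k$. Since $Q_k\leq\frac12\eps^2I$, Lemma~\ref{lem:coupling} applies with $\Sigma_k=\eps^2I$ for all $k$. On $I_k\times\R^d$, set
$$
R_k=\big\langle R^{(t_k,Y_k,a)}\big\rangle_k,\qquad V_k=\frac{2L_2}{\kappa\eps}R_k+2L_3\rho_{Y_k}.
$$
We write $V$ for the function equal to $V_k$ on the $k$-th window. By Lemma~\ref{lem:smooth},
\begin{equation}\label{logsmooth}
V\geq0,\qquad|D^jV|\leq C(j)\,\eps^{-j}V.
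\end{equation}
Finally, set $U_N=1$ and, by backward induction,
\begin{align}
H_k(s,\xi)&=\E^W\Big[\exp\Big(-\int_s^{t_{k+1}}V_k(s',X_{s'})\,ds'\Big)U_{k+1}(X_{t_{k+1}})\Big],\quad s\in I_k,\label{defH}\\
U_k(\xi)&=\E_k\big[\ell_k(\xi-Y_k)H_k(t_k,\xi)\big].\label{defU}
\end{align}
In~\eqref{defH}, $X$ solves~\eqref{replay} with $X_s=\xi$, and only $W$ is integrated. Thus $H_k$ is $\cF_{k+1}$-measurable and $U_k$ is $\cF_k$-measurable. By Lemma~\ref{lem:coupling}$(i)$, formula~\eqref{defU} is a weighted average, so all these functions take values in $[0,1]$.

\begin{lemma}\label{lem:reg}
Almost surely, $|D^jU_k|+|D^jH_k|\leq C(j)\,\eps^{-j}$ for all $j$ and $k$. Moreover, $H_k$ is continuously differentiable in time, and $\cL_kH_k=V_kH_k$ on $I_k\times\R^d$.
\end{lemma}

\begin{proof}
Fix $k$ and, outside a null set, the path of $B$ up to $t_k$. Let $X$ solve~\eqref{replay} with $X_{t_k}=\xi$. Iterating~\eqref{defH}--\eqref{defU}, we get
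$$
U_k(\xi)=\E^\xi\exp\Big(-\int_{t_k}^{t_N}V(s,X_s)\,ds\Big),
$$
where $\E^\xi$ integrates $W$ and the remaining increments of $B$ against the probability density $\prod_{i=k}^{N-1}\ell_i(X_{t_i}-Y_i)$.

Define matrices $G_s$ by $G_{t_k}=I$ and $G_s=(I-\eps^{-2}(s-t_i)\sigma_i^2)G_{t_i}$ for $s\in I_i$. They depend only on $B$, and have operator norm at most $1$. Let $\delta\in\R^d$. In the formula for $U_k(\xi+\delta)$, translate $W$ by the path whose derivative is $-\eps^{-2}\sigma_iG_{t_i}\delta$ on $I_i$. The trajectory starting from $\xi+\delta$ becomes $X_s+G_s\delta$. The function $\log\ell_i$ is quadratic, with Hessian $\eps^{-2}I-(\eps^2I-Q_i)^{-1}$. Hence the Cameron--Martin formula, applied with $B$ fixed, gives
\begin{equation}\label{CM}
U_k(\xi+\delta)=\E^\xi\big[e^{\Xi\cdot\delta-\frac12\delta\cdot J\delta}\,e^{-\Theta(\delta)}\big],\qquad
\Theta(\delta)=\int_{t_k}^{t_N}V(s,X_s+G_s\delta)\,ds.
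\end{equation}
Here $\Xi$ is a random vector that does not depend on $\delta$ or on $V$, and
$$
J=\sum_{i=k}^{N-1}G_{t_i}^\top\big(\eps^{-4}Q_i+(\eps^2I-Q_i)^{-1}-\eps^{-2}I\big)G_{t_i}.
$$
Since $0\leq Q_i\leq\frac12\eps^2I$, the matrix in parentheses lies between $0$ and $3\eps^{-4}Q_i$. For the same reason,
$$
G_{t_i}^\top G_{t_i}-G_{t_{i+1}}^\top G_{t_{i+1}}=G_{t_i}^\top\big(2\eps^{-2}Q_i-\eps^{-4}Q_i^2\big)G_{t_i}\geq\tfrac32\eps^{-2}G_{t_i}^\top Q_iG_{t_i}.
$$
Summing over $i$, we find that $0\leq J\leq2\eps^{-2}I$, whatever the number of windows.

With $V$ replaced by $0$, identity~\eqref{CM} reads $\E^\xi e^{\Xi\cdot\delta-\frac12\delta\cdot J\delta}=1$. Therefore $\E^\xi e^{\Xi\cdot\delta}\leq e^{|\delta|^2/\eps^2}$ for all $\delta$, and $\E^\xi|\Xi|^j\leq C(j)\,\eps^{-j}$. By~\eqref{logsmooth},
$$
|D_\delta^je^{-\Theta}|\leq C(j)\,\eps^{-j}(1+\Theta)^je^{-\Theta}\leq C(j)\,\eps^{-j}.
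$$
We may thus differentiate~\eqref{CM} under the expectation at $\delta=0$, and the bounds for $U_k$ follow.

In~\eqref{defH}, a change of $\xi$ only translates $X$. So the bounds for $H_k$ follow from those for $U_{k+1}$ and from~\eqref{logsmooth}. The last assertion is the Feynman--Kac formula, for smooth data with polynomial growth and a nonnegative potential.
\end{proof}

\begin{lemma}\label{lem:large}
Given $L_3$, one can choose $\kappa$ and $T_0$, independently of $\eps$ and $z_0$, so that $U_0(x_0)>3/4$.
\end{lemma}

\begin{proof}
Let $X$ solve~\eqref{replay} with $X_{t_0}=x_0+Z_0$. Then $X_{t_k}-Y_k=Z_k$. By Lemma~\ref{lem:coupling}, $\hat\E|Z_k|^2=d\eps^2$, and $\hat\E\rho_{Y_k}(X_s)\leq C$ for $s\in I_k$. It\^o's formula under $\hat\PP$ gives
$$
\hat\E\sum_k\int_{I_k}R_k(s,X_s)\,ds\leq\hat\E\Big[\tilde\psi(t_N,X_{t_N})-\tilde\psi(t_0,X_{t_0})+\sum_kf_k\Big]+C\eps.
$$
The right-hand side is at most $C\eps$, by Lemma~\ref{lem:smooth}$(i)$, the Lipschitz continuity of $u$, and~\eqref{nearopt}. Since $1-e^{-y}\leq y$, we deduce that
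$$
\int\big(1-U_0(\xi)\big)\gamma_{\eps^2I}(\xi-x_0)\,d\xi\leq\hat\E\int_{t_0}^{t_N}V(s,X_s)\,ds\leq C\big(\kappa^{-1}+L_3T_0\big).
$$
If $U_0(x_0)\leq3/4$, then $1-U_0\geq1/8$ on a ball of radius $\eps/C$ around $x_0$, by Lemma~\ref{lem:reg}. The left-hand side is then at least $1/C$. This is impossible when $\kappa$ is large and $T_0$ is small.
\end{proof}

\begin{proposition}\label{prop:touch}
There exists $\kappa$, depending only on $L,T,d$, with the following property. Let $w\leq0$ be a continuous function on $\Gamma$, and let $z_0=(t_0,x_0)\in\Gamma$ satisfy $w(z_0)>-\eps$. Then there exist $z=(t,x)\in\Gamma$, $a\in A$, and a smooth function $\theta$ with $|\partial_t^iD^j\theta|\leq C(i+j)\,\eps^{-2i-j}$ for all $i,j\geq0$, such that:
\begin{itemize}
\item[$(i)$] $w+\kappa\eps\theta$ attains its maximum over $\Gamma$ at $z$;
\item[$(ii)$] $w(z)\geq-\kappa\eps$ and $|t-t_0|<2$;
\item[$(iii)$] $\cL^{q(z,a)}(\psi-\kappa\eps\theta)(z)+f(z,a)\leq C\eps$.
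\end{itemize}
\end{proposition}

\begin{proof}
We perform the above construction from $z_0$. By Lemma~\ref{lem:reg}, we can fix $\Lambda\geq1$, independent of $L_3,\kappa,T_0$, such that $\eps^2|D^2H_k|\leq\Lambda/2$. Set $\zeta(x)=|x-x_0|^2/(1+|x-x_0|^2)$. For $z=(t,x)\in\Gamma$, $s\in I_k$ and $\xi\in\R^d$, define
$$
\Psi_k(z,s,\xi)=\frac{w(z)}{\kappa\eps}+H_k(s,\xi)-\frac{\Lambda|x-\xi|^2}{2\eps^2}-\frac{|t-s|^2}{\eps^4}-\frac{s-t_0}{T_0}-\zeta(x).
$$
Only the term $H_k$ is random. It is at most $1$, and all the other terms are nonpositive. So wherever $\Psi_k>1/2$, we have
\begin{equation}\label{loc}
\begin{gathered}
H_k(s,\xi)>\tfrac12,\qquad|x-\xi|\leq\eps,\qquad|t-s|\leq\eps^2,\\
s-t_0<T_0/2,\qquad|x-x_0|<1,\qquad w(z)\geq-\kappa\eps.
\end{gathered}
\end{equation}
In particular $s<t_N$ at such a point, because $t\leq T$. These bounds also show that $m_k=\sup\Psi_k$ is attained whenever it exceeds $1/2$.

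\smallskip
\emph{Choice of the point.} By Lemma~\ref{lem:large} and~\eqref{defU}, $H_0(t_0,x_0)>3/4$ with positive probability. On this event $m_0>1/2$, since $\kappa\geq4$. Let $k$ be the largest index such that $\PP(m_k>1/2)>0$. We claim that, almost surely, $\Psi_k\leq1/2$ on $\{s=t_{k+1}\}$. If $k+1=N$, this has just been observed. Otherwise $\Psi_{k+1}\leq1/2$ everywhere, almost surely. Since $H_k(t_{k+1},\xi)=U_{k+1}(\xi)$ is a weighted average of $H_{k+1}(t_{k+1},\xi)$, the claim follows from Fubini's theorem.

We can therefore fix a path of $B$ for which the conclusions of Lemma~\ref{lem:reg} hold, and for which $\Psi_k$ attains its maximum $m_k>1/2$ at a point $(z,s,\xi)$ with $s<t_{k+1}$. Assertion $(ii)$ follows from~\eqref{loc}. Write $H=H_k$. Maximality in $\xi$, and with respect to increasing $s$, gives
\begin{equation}\label{first}
DH(s,\xi)=\frac{\Lambda(\xi-x)}{\eps^2},\qquad\frac{2(s-t)}{\eps^4}\geq\partial_sH(s,\xi)-\frac1{T_0}.
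\end{equation}

\smallskip
\emph{Choice of the test function.} Let $P=\eps^2D^2H(s,\xi)$ and $G=\Lambda(\Lambda I-P)^{-1}$, whose operator norm is at most $2$. Set $\xi(x')=\xi+G(x'-x)$ and
$$
\theta_0(t',x')=H(s,\xi(x'))-\frac{\Lambda|x'-\xi(x')|^2}{2\eps^2}-\frac{|t'-s|^2}{\eps^4}-\frac{s-t_0}{T_0}-\zeta(x').
$$
Then $w/(\kappa\eps)+\theta_0\leq m_k$ on $\Gamma$, with equality at $z$. Let $\chi$ be the parabolic rescaling of a fixed cutoff function with values in $[0,1]$, so that $\chi=1$ near $z$ and $\chi$ is supported in $\{|t'-t|\leq\eps^2,\ |x'-x|\leq\eps\}$. The function $\theta=\chi\theta_0$ satisfies the required bounds, by~\eqref{loc} and Lemma~\ref{lem:reg}. Since $w\leq0<m_k$, we still have $w/(\kappa\eps)+\theta\leq m_k$, with equality at $z$. This proves $(i)$.

\smallskip
\emph{The differential inequality.} By~\eqref{first},
$$
\partial_t\theta(z)\geq\partial_sH(s,\xi)-1/T_0,\qquad D(\theta+\zeta)(z)=DH(s,\xi).
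$$
For $y\in\R^d$, the concave function $y'\mapsto y'\cdot Py'-\Lambda|y-y'|^2$ is maximal at $y'=Gy$, and its maximum is $\eps^2\,y\cdot D^2(\theta+\zeta)(z)y$. Hence, for all $y,y'\in\R^d$,
$$
y\cdot D^2(\theta+\zeta)(z)y\geq y'\cdot D^2H(s,\xi)y'-\Lambda\eps^{-2}|y-y'|^2.
$$
We apply this to the columns of $\sigma(z,a)$ and $\sigma(t_k,Y_k,a)$. By~\eqref{H} and~\eqref{loc}, $|q(z,a)-q(t_k,Y_k,a)|^2\leq C\eps^2\rho_{Y_k}(\xi)$. Since $|DH|\leq C/\eps$ and $\zeta$ has bounded derivatives, we obtain, for every $a\in A$,
\begin{equation}\label{mismatch}
\cL^{q(z,a)}\theta(z)\geq\cL^{q(t_k,Y_k,a)}H(s,\xi)-C\rho_{Y_k}(\xi)-1/T_0.
\end{equation}
The constant $C$ in~\eqref{mismatch} does not depend on $L_3,\kappa,T_0$. We take $L_3$ equal to it, and then choose $\kappa$ and $T_0$ by Lemma~\ref{lem:large}.

Now average~\eqref{mismatch}. Since $\cL_kH=V_kH\geq V_k/2$ at $(s,\xi)$, we get
$$
\big\langle\cL^{q(z,a)}\theta(z)\big\rangle_k\geq\frac{L_2}{\kappa\eps}R_k(s,\xi)-\frac1{T_0}.
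$$
On the other hand, $\langle\cL^{q(z,a)}\psi(z)+f(z,a)\rangle_k\leq L_2R_k(s,\xi)$ by Lemma~\ref{lem:smooth}$(iii)$. So the average of the left-hand side of $(iii)$ is at most $\kappa\eps/T_0$, and $(iii)$ holds for some $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Set $\omega(t)=e^{(L+1)(T-t)}$ and $e_T=\sup_{\Gamma_T}|v-g|$. Since $|\psi-u|\leq C\eps$, it is enough to estimate $v-\psi$.

Let $m=\sup_\Gamma(v-\psi)/\omega$. Then $m\leq C$, and we may assume that $m>0$. The function $w=v-\psi-m\omega$ has supremum $0$, so Proposition~\ref{prop:touch} provides $z$, $a$ and $\theta$. If $z\in\Gamma_T$, then $w(z)\geq-\kappa\eps$ gives $m\leq e_T+C\eps$. Otherwise, consider
$$
\varphi=\psi+m\omega-\kappa\eps\theta+w(z)+\kappa\eps\theta(z).
$$
It satisfies the bounds of Definition~\ref{def:cons}, with a constant $K$ depending only on $L,L',T,d,r$. We have $v\leq\varphi$ on $\Gamma$ with equality at $z$, and $|\varphi-u-m\omega|\leq C\eps$. By~\eqref{Fnew} and Proposition~\ref{prop:touch}$(iii)$,
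$$
F[\varphi](z)\geq(L+1)m\omega(t)-Lm\omega(t)-C\eps\geq m-C\eps.
$$
Monotonicity now gives
$$
0=S(z,v)\geq S(z,\varphi)\geq m-C\eps-\cE(K,\eps).
$$
In both cases $m\leq e_T+C\eps+\cE(K,\eps)$, which is the upper bound for $v-u$.

We recall the known argument for the lower bound. Let $m=\sup_\Gamma(\psi-v)/\omega$, assume that $m>0$, and set $w=\psi-v-m\omega$. Choose $z_0$ with $w(z_0)>-\eps/2$, and let $\zeta$ be as above. Then $w-\eps\zeta$ attains its maximum $\mu\in[-\eps,0]$ at some $z\in\Gamma$. If $z\in\Gamma_T$, then $m\leq e_T+C\eps$. Otherwise $\varphi=\psi-m\omega-\eps\zeta-\mu$ touches $v$ from below at $z$. By~\eqref{Fnew} and the first inequality of Lemma~\ref{lem:smooth}$(iii)$, $F[\varphi](z)\leq C\eps-m$. Hence $0\leq S(z,\varphi)\leq C\eps-m+\cE(K,\eps)$, and the proof is complete.
\end{proof}

\begin{remark}\label{rk:stat}
Suppose that the data do not depend on time, that $c\leq-c_0<0$, and that the stationary equation has a bounded Lipschitz solution $u$. Let $v$ be a bounded continuous solution of a monotone scheme for this equation on a closed set $\Gamma_0\subset\R^d$. Take $T=4$, $g=u$ and $\Gamma=[0,4]\times\Gamma_0$, so that $\psi$ does not depend on time, and repeat the last proof with $\omega=1$ and $t_0=2$. The time $t$ given by Proposition~\ref{prop:touch} lies in $(0,4)$, so $\partial_t\theta(z)=0$. We can then test the scheme with $\varphi(t,\cdot)$, and the zero order term contributes at least $c_0m-C\eps$. The lower bound is obtained in the same way. Thus $|v-u|\leq C(\eps+\cE(K,\eps))$, where the constants also depend on $c_0$ and on the bounds for $u$. This removes the loss in the stationary estimate of~\cite{BJ05} as well.
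\end{remark}

\appendix

\section{Further comments on the exponents}\label{app:sharp}
Particular problems and schemes may converge faster, but the following examples show that the general orders cannot be improved.

\begin{example}
In the problem~\eqref{intro} we have $u=0$. If $G$ is a centered Gaussian variable, then by symmetry, for all $a$ and $x$,
$$
\E|a-\sin(x+G)|\geq\tfrac12\E|\sin(x+G)-\sin(x-G)|=|\cos x|\,\E|\sin G|.
$$
We apply this on $[k\tau,(k+1)\tau]$, conditionally on the past at time $k\tau$, with $G=X_s-X_{k\tau}$. Since $\E|\cos X_{k\tau}|\geq e^{-T/2}$, we get $u^\tau(0,0)\geq\tau^{1/2}/C$ for $\tau\leq1$. Hence the order in Theorem~\ref{thm:pc} is optimal.
\end{example}

\begin{example}
This is the usual effect of numerical viscosity. Let $d=1$, $\sigma=b=c=f=0$ and $g(x)=\min(|x|,1)$, so that $u=g$. Take the explicit scheme with $\tau=h^2$ and with weights $1/(2h)$ at $y=\pm h$. It satisfies~\eqref{fdcons}. We have $v(0,0)=\E g(Y)$, where $Y$ is a sum of $T/h^2$ independent steps, equal to $h$ and to $-h$ with probability $h/2$ each, and to $0$ otherwise. By the central limit theorem, $Y/\sqrt{Th}$ converges in law to a standard Gaussian. Hence $v(0,0)-u(0,0)\geq h^{1/2}/C$ for small $h$, which matches Corollary~\ref{cor:fd}.
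\end{example}

\section{A smoothing result}\label{app:smooth}
We prove Lemma~\ref{lem:smooth}. As in~\cite{K00}, we mollify a function that is an approximate subsolution for all nearby coefficients. The relative bounds in $(ii)$ and $(iii)$ come from using a kernel with exponential tails.

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Consider the sup-convolution
$$
\bar u(t,x)=\max_{\xi\in\R^d}\big(u(t,\xi)-|x-\xi|^2/\eps\big).
$$
It has the same Lipschitz and H\"older constants as $u$. Every maximizer satisfies $|x-\xi|\leq C\eps$, and $|\bar u-u|\leq C\eps$. We claim that, for every $a\in A$ and every constant triple $q'=(\sigma',b',f')$ with $|q'|\leq3L$,
\begin{equation}\label{distr}
\cL^{q'}\bar u+f'+C\big(\eps+|q'-q(\cdot,\cdot,a)|^2/\eps\big)\geq0
\end{equation}
in the sense of distributions on $(-7,T)\times\R^d$.

Fix $(t,x)$, a maximizer $\xi$, and a small $\delta>0$. Let $X$ solve~\eqref{sde} from $(t,\xi)$ with the constant control $a$, and let $X'=x+\delta b'+\sigma'(W_{t+\delta}-W_t)$. By definition,
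$$
\bar u(t+\delta,X')\geq u(t+\delta,X_{t+\delta})-|X'-X_{t+\delta}|^2/\eps.
$$
Dynamic programming gives $\E u(t+\delta,X_{t+\delta})\geq u(t,\xi)-\delta f(t,\xi,a)-C\delta^{3/2}$. Also, with $b$ and $\sigma$ evaluated at $(t,\xi,a)$,
$$
\E|X'-X_{t+\delta}|^2\leq|x-\xi|^2+\delta\big(2(x-\xi)\cdot(b'-b)+|\sigma'-\sigma|^2\big)+C\delta^{3/2}.
$$
Using $|x-\xi|\leq C\eps$ and Young's inequality, we obtain
$$
\frac{\E\bar u(t+\delta,X')-\bar u(t,x)}\delta+f'+C\Big(\eps+\frac{|q'-q(t,x,a)|^2}\eps\Big)\geq-\frac{C\delta^{1/2}}\eps.
$$
Integrating against a nonnegative test function and letting $\delta\to0$ proves~\eqref{distr}. The argument also applies to test functions that are compactly supported in time and rapidly decreasing in space.

Let $\eta$ and $\tilde\eta$ be smooth probability densities with compact supports in $(4,5)$ and $(2,7)$ respectively, with $\tilde\eta>0$ on $[3,6]$. Let $\vartheta$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|x|^2})$. Set
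$$
\eta_\eps(t,x)=\eps^{-d-2}\eta(t/\eps^2)\,\vartheta(x/\eps),\qquad\psi=\eta_\eps*\bar u,
$$
and define $\tilde\eta_\eps$ and $\tilde\psi$ in the same way. For $t\in[0,T_\eps]$, these convolutions involve only times in $(-7,T)$. Assertion $(i)$ follows from the regularity of $\bar u$. The kernels satisfy
\begin{equation}\label{kernel}
|D^j\tilde\eta_\eps|\leq C(j)\,\eps^{-j}\tilde\eta_\eps,\qquad
\eta_\eps\big((t,x)-\cdot\big)\leq C\tilde\eta_\eps\big((s,\xi)-\cdot\big),
\end{equation}
the second inequality being valid for $|t-s|\leq\eps^2$ and $|x-\xi|\leq\eps$.

Fix $e=(t',y,a)$. By~\eqref{distr} and~\eqref{H}, there is $C_0$ such that
$$
\mu=\cL^{q(e)}\bar u+f(e)+C_0\eps\rho_y
$$
is a nonnegative measure at the times of $(-7,T)$ within $8\eps^2$ of $t'$. Let $c_d=\int|x|^2\vartheta(x)\,dx$, so that $\tilde\eta_\eps*\rho_y=\rho_y+c_d$, and take $L_1=C_0(1+c_d)+1$. Then
$$
R^e(s,\xi)=(\tilde\eta_\eps*\mu)(s,\xi)+\eps+(L_1-C_0)|\xi-y|^2/\eps.
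$$
Together with the first inequality in~\eqref{kernel}, this proves $(ii)$. It also shows that $R^e\geq\eps\rho_y$.

To prove $(iii)$, set $\mathcal N(q')=\cL^{q'}\psi(z)+f'$, $q^0=q(e)$ and $q^1=q(z,a)$. Convolving~\eqref{distr} with $\eta_\eps$ and using~\eqref{H}, we get
\begin{equation}\label{Nlow}
\mathcal N(q')\geq-C\big(\eps+|q'-q^1|^2/\eps\big).
\end{equation}
The choice $q'=q^1$ gives the first inequality of $(iii)$, for all $z$ and $a$. Next, by~\eqref{kernel},
$$
\mathcal N(q^0)\leq(\eta_\eps*\mu)(z)\leq C(\tilde\eta_\eps*\mu)(s,\xi)\leq CR^e(s,\xi).
$$
Finally, $\mathcal N$ is a polynomial of degree at most two, whose second derivatives are bounded by $C/\eps$. Therefore
$$
\mathcal N(q^1)\leq2\mathcal N(q^0)-\mathcal N(2q^0-q^1)+C|q^1-q^0|^2/\eps.
$$
Since $|q^1-q^0|^2\leq C\eps^2\rho_y(\xi)$, inequality~\eqref{Nlow} bounds the last two terms by $C\eps\rho_y(\xi)\leq CR^e(s,\xi)$. This gives the second inequality of $(iii)$.
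\end{proof}

\end{document}
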